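# A global existence result for generalised KPZ equations, with application to the anisotropic KPZ and sine-Gordon models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider scalar singular stochastic PDEs on the torus, with multiplicative noise and a nonlinearity which is quadratic in the gradient. The theory of regularity structures solves them up to a possible explosion time. We prove, in any dimension and in the whole subcritical regime, that a solution cannot explode while it stays bounded. We then show that it never explodes if the coefficients and their derivatives are bounded. No Cole–Hopf transform, damping or invariant measure is required. The proof adapts a splitting procedure used by Morlais for quadratic BSDEs with jumps.

## 1. Introduction

The question studied in this paper is whether the solutions of the generalised KPZ equation

$$
\partial_t u=\Delta u+f^{ij}(u)\,\partial_iu\,\partial_ju+g^i(u)\,\partial_iu+h(u)+\sigma^l(u)\,\xi_l \tag{1}
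$$

exist for all times. Here $u$ is a real function on $\mathbb R_+\times\mathbb T^d$, the coefficients are smooth, and repeated indices are summed. The finitely many noises $\xi_l$ have parabolic regularity $\alpha-2$. The equation is subcritical when $\alpha>0$, and the theory built in [13], [4], [7] and [2] then provides renormalised solutions locally in time.

Global existence is known for equations with strong damping [9], [11], but (1) has none. For the standard KPZ equation, it follows from the Cole–Hopf transform [12] or from the paracontrolled estimates of [20]. When $f=g=0$, it was obtained in [5] if $\sigma$ has suitable zeros, and in [6] and [18] for bounded $\sigma$ and $\alpha$ in a part of $(2/3,1)$. For the sine-Gordon model, [1] reaches $\beta^2<6\pi$, that is $\alpha>1/2$, whereas local solutions exist for $\beta^2<8\pi$ [8].

In contrast with these papers, we allow every $\alpha>0$ and an arbitrary quadratic form $f(u)$. As far as we know, global existence was open in this generality, and even for the anisotropic KPZ equation with additive noise. The difficulty is that the uniform norm is invariant under the scaling of the quadratic term. A bound on this norm therefore does not allow one to restart the local theory.

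The same norm is critical for quadratic BSDEs. Morlais [17] deals with it by cutting a large terminal condition into $N$ small pieces and recentring the generator, at each stage, at the solution already constructed (see also Tevzadze [19]). Two facts make this work. Each increment is no larger than its own piece, and the required smallness does not deteriorate along the iteration.

We apply this procedure on short time intervals, after freezing the coefficient $f$. The solution of (1) is reached from zero by $N+1$ perturbations, each of them small in the uniform norm. The first $N$ add a fraction of the initial condition, and the last one switches on the noise. A second recentring, at large constants, then bounds the uniform norm itself.

Three ingredients have other precedents. The conclusion of Lemma 4 is of a classical type [16], although we obtain it by splitting. Comparison with the noiseless equation at small scales is used in [9] and [11]. The comparison principle is used in [5], with constant barriers. Our barrier argument is elementary and is all that is needed when $f=0$; the main contribution is the treatment of a general $f$.

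Section 2 describes the setting. Section 3 contains the main theorem and its proof, and Section 4 relaxes the assumptions. Section 5 gives the probabilistic consequences. Two technical proofs are postponed to the appendix.

## 2. The model and preliminaries

We write $|\varphi|_\infty$ for the uniform norm on $\mathbb T^d$, and $|\varphi|_\eta=|\varphi|_\infty+[\varphi]_\eta$ for the norm of the Hölder space $C^\eta$. The heat semigroup $P_t$ is a contraction for both norms. Moreover, there is $c\ge1$ such that

$$
|\nabla P_t\varphi|_\infty\le c\,t^{-1/2}|\varphi|_\infty,\qquad |P_t\varphi|_\eta\le c\,t^{-\eta/2}|\varphi|_\infty,\qquad 0<t\le1. \tag{2}
$$

For $z=(t,x)$, we set $\|z\|=|t|^{1/2}+|x|$. Since the regularity assigned to the noise can always be lowered slightly, we take $\alpha\in(0,1)$ irrational. We also fix

$$
0<\eta<\alpha/2,\qquad 2-\alpha<\gamma<2,\qquad \bar\gamma=\gamma+\alpha-2 .
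$$

### 2.1 Preliminaries about regularity structures

We use the standard regularity structure of (1), see [13, Section 8] and [4]. Let $\mathcal U$ and $\mathcal F$ be the smallest sets of symbols with the following properties.

- $\mathcal U$ contains the monomials $X^k$ and the symbols $\mathcal I\tau$, for $\tau\in\mathcal F$.
- $\mathcal F$ contains the finite products of elements of $\mathcal U$, multiplied either by one noise symbol $\Xi_l$, or by at most two symbols $\mathcal I_i\tau$ with $\tau\in\mathcal F$.

Here $\mathcal I_i=\partial_i\mathcal I$, and $\mathcal I$ vanishes on monomials. Degrees add under products, with $|\Xi_l|=\alpha-2$, $|\mathcal I\tau|=|\tau|+2$ and $|\mathcal I_i\tau|=|\tau|+1$. When $f=g=0$, the symbols containing $\mathcal I_i$ may be omitted.

The products of elements of $\mathcal U$ span a function-like sector, in which every symbol other than $\mathbf 1$ has degree at least $\alpha$. The derivatives of the elements of $\mathcal U$ span a sector of regularity $\alpha-1$, and $\mathcal F$ spans a sector of regularity $\alpha-2$.

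A *model* $Z=(\Pi,\Gamma)$ is always periodic in space and admissible for the usual truncation of the heat kernel. It is *smooth* if all the functions $(z,z')\mapsto(\Pi_z\tau)(z')$ are smooth. We write $\|Z\|_T$ for its norm on $[-2,T+3]\times\mathbb T^d$.

For $\theta\le1$, the space $\mathcal D^{\gamma,\nu}$ of modelled distributions on $(0,\theta]\times\mathbb T^d$ is defined in [13, Definition 6.2]. Let $\mathcal Q_b$ be the projection on degree $b$. The norm $\|U\|_{\gamma,\nu}$ is the least $C$ such that

$$
|\mathcal Q_bU(z)|\le C\,t^{\frac{(\nu-b)\wedge0}2},\qquad
|\mathcal Q_b(U(z)-\Gamma_{zz'}U(z'))|\le C\,\|z-z'\|^{\gamma-b}(t\wedge t')^{\frac{\nu-\gamma}2}
$$

for all $b<\gamma$ and $\|z-z'\|^2\le t\wedge t'$. We abbreviate $\|\cdot\|_*=\|\cdot\|_{\bar\gamma,2\eta-2}$.

We denote by $G\varphi$ the Taylor lift of $(t,x)\mapsto P_t\varphi(x)$. We denote by $\mathcal P$ the lift of convolution with the heat kernel over positive times, truncated at degree $\gamma$.

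We use four results of [13]. In each of them, the constants are uniform in $\theta\in(0,1]$ and depend on the model only through a bound on its norm.

**(P1)** (Lemma 7.5.) We have $\|G\varphi\|_{\gamma,\eta}\le C|\varphi|_\eta$.

**(P2)** (Theorem 7.1 and Lemma 7.3.) If $Y$ takes its values in the span of $\mathcal F$, then

$$
\|\mathcal PY\|_{\gamma,\eta}\le C\theta^{\eta/2}\|Y\|_*,\qquad \|\mathcal PY\|_{\gamma,0}\le C\theta^{\eta}\|Y\|_* .
$$

**(P3)** (Proposition 6.13.) On the function-like sector, composition with a smooth function is bounded and Lipschitz on bounded subsets of $\mathcal D^{\gamma,0}$. The constants involve only finitely many derivatives of the function, on an interval containing the values of the $\mathbf 1$-components.

**(P4)** (Propositions 6.12 and 6.15.) If $A$ is function-like and $U,U'$ take their values in the span of $\mathcal U$, then

$$
\begin{aligned}
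\|A\|_*+\|A\,\Xi_l\|_*&\le C\|A\|_{\gamma,0},\\
\|A\,\partial_iU\|_*&\le C\|A\|_{\gamma,0}\|U\|_{\gamma,\eta},\\
\|A\,\partial_iU\,\partial_jU'\|_*&\le C\|A\|_{\gamma,0}\|U\|_{\gamma,\eta}\|U'\|_{\gamma,\eta}.
\end{aligned}
$$

### 2.2 Description of the equation

Given a model, equation (1) with initial condition $u_0\in C^\eta$ means

$$
U=Gu_0+\mathcal P\big(Q(U)+L(U)\big), \tag{3}
$$

where

$$
Q(U)=f^{ij}(U)\,\partial_iU\,\partial_jU,\qquad L(U)=g^i(U)\,\partial_iU+h(U)+\sigma^l(U)\,\Xi_l .
$$

The solution $u$ is the reconstruction of $U$, which is also its $\mathbf 1$-component. Other initial times are handled by translating the model. A fixed smooth forcing term may be added to $L$. It is estimated like $h$ throughout, and the constants then depend on it as well.

The local theory [13, Theorem 7.8, Proposition 7.11, Corollary 7.12] reads as follows.

**(P5)** There is a unique maximal solution, defined on an interval $[0,\zeta)$. It is continuous, it is locally $\alpha$-Hölder at positive times, and it can be restarted from any time before $\zeta$. If $\zeta<\infty$, then $|u(t)|_\eta\to\infty$ as $t\uparrow\zeta$. If $t<\zeta$, the solutions for nearby models and initial conditions exist on $[0,t]$ and depend continuously on these data in the uniform norm.

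## 3. The generalised KPZ equation

### 3.1 Main assumptions

We use one assumption on the model and one on the coefficients.

**(H₁)** On every compact time interval, $Z$ is a limit of smooth models.

**(H₂)** The functions $f,g,h,\sigma$ are bounded, and so is each of their derivatives.

Assumption (H₁) holds for every model obtained by mollifying the noise, renormalising and passing to the limit.

### 3.2 Theoretical results

**Theorem 1.** *Let $d\ge1$, $T>0$ and $u_0\in C^\eta$.*

*(i) Consider arbitrary smooth coefficients and an arbitrary model. For every $M\ge1$, there is a constant $C$ such that, if $0<t\le T$, $t<\zeta$ and $|u|\le M$ on $[0,t]\times\mathbb T^d$, then*

$$
|u(t)|_\eta\le C\,(t\wedge1)^{-\eta/2}. \tag{4}
$$

*This constant does not depend on $u_0$, and it depends on $Z$ only through a bound on $\|Z\|_T$. In particular, $\zeta<\infty$ implies $\sup_{t<\zeta}|u(t)|_\infty=\infty$.*

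*(ii) Under (H₁) and (H₂), we have $\zeta=\infty$. Moreover,*

$$
|u(t)|_\infty\le|u_0|_\infty+1+t/\theta_0,\qquad 0\le t\le T, \tag{5}
$$

*where $\theta_0>0$ depends only on the coefficients and on a bound on $\|Z\|_T$.*

The proof uses two lemmas, which are established in the appendix. The first is a form of the local theory which respects the scaling of the quadratic term.

**Lemma 1.** *For $M\ge1$, there is $\delta\in(0,1]$ with the following property. Let $s\in[0,T]$, $\theta>0$ and $\lambda=\theta^{\eta/2}$, and assume that*

$$
\lambda\le\delta,\qquad|\varphi|_\infty\le M,\qquad\lambda|\varphi|_\eta\le\delta .
$$

*(a) The solution $u$ started from $\varphi$ at time $s$ exists beyond $s+\theta$, and*

$$
\sup_{0\le r\le\theta}|u(s+r)-P_r\varphi|_\infty\le1,\qquad\lambda\,|u(s+\theta)-P_\theta\varphi|_\eta\le\delta/8 .
$$

*(b) The noiseless equation*

$$
\partial_tv=\Delta v+f^{ij}(v)\,\partial_iv\,\partial_jv,\qquad v(s)=\varphi, \tag{6}
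$$

*has a continuous solution on $[s,s+\theta]$, smooth after time $s$. On this interval, $|v|\le M+1$ and $|u-v|\le\lambda$.*

*The number $\delta$ depends only on $M$, on a bound on $\|Z\|_T$, and on bounds for finitely many derivatives of the coefficients on $[-M-1,M+1]$.*

**Lemma 2.** *Assume (H₁). If two solutions start at the same time from ordered initial conditions, they remain ordered as long as both exist.*

### 3.3 Proof of the main existence result

The argument has four steps.

- We first show that a gradient bound survives a perturbation which is small in the uniform norm. The permitted size of the perturbation does not depend on the gradient bound.
- We iterate this statement over $N$ pieces of the initial condition, for a noiseless equation with frozen coefficient.
- We treat the noise as one more small piece, which proves (i).
- We recentre the coefficients at large constants to construct barriers, which proves (ii).

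#### 3.3.1 Step 1: one small piece

For $K\ge1$, we set

$$
\varepsilon=\frac1{64\,c^2K}. \tag{7}
$$

**Lemma 3.** *Let $S\le1$ and $B\ge1$, and let $w,\bar w\in C([0,S);C^1(\mathbb T^d))$. Assume that $w$ is a mild solution of $\partial_tw-\Delta w=R$, with $|R|\le K|\nabla w|^2$. Assume also that, for $0<t<S$,*

$$
|w(t)-\bar w(t)|_\infty\le\varepsilon,\qquad|\nabla\bar w(t)|_\infty\le Bt^{-1/2}.
$$

*Then $|\nabla w(t)|_\infty\le8Bt^{-1/2}$ for $0<t<S$.*

*Proof.* The function $t^{1/2}|\nabla w(t)|_\infty$ is continuous and vanishes at $0$. Suppose that it reaches $8B$, for the first time at $t$, and put $D=8Bt^{-1/2}$. On $[t/2,t]$, we have

$$
|\nabla w|^2\le2D^2,\qquad|\nabla\bar w|\le D/4 .
$$

For $r\le t/2$, we apply Duhamel's formula on $[t-r,t]$, writing $w=\bar w+(w-\bar w)$ at time $t-r$. By (2),

$$
D=|\nabla w(t)|_\infty\le\frac D4+c\,\varepsilon\,r^{-1/2}+4cKD^2r^{1/2}.
$$

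We choose $r^{1/2}=(16cKD)^{-1}$, which satisfies $r\le t/2$ because $D\ge t^{-1/2}$. By (7), each term on the right is then equal to $D/4$. This is a contradiction. ∎

#### 3.3.2 Step 2: the iterative procedure

Let $S\le1$, and let $a(t,x)$ be a matrix field on $[0,S]\times\mathbb T^d$ with $|a^{ij}p_ip_j|\le K|p|^2$. We assume that $a$ is smooth outside finitely many times, but we assume no bound on its derivatives. Consider the frozen equation

$$
\partial_tw=\Delta w+q(t,x,\nabla w),\qquad q(t,x,p)=a^{ij}(t,x)\,p_ip_j . \tag{8}
$$

For a $C^1$ initial condition, Picard iteration and (2) give a mild solution, which can be continued as long as its $C^1$ norm stays bounded. By interior parabolic regularity, it is classical outside the exceptional times.

If $w$ and $\bar w$ are two solutions, the increment $y=w-\bar w$ solves the recentred equation

$$
\partial_ty=\Delta y+q(t,x,\nabla\bar w+\nabla y)-q(t,x,\nabla\bar w).
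$$

The recentred nonlinearity vanishes where $\nabla y=0$. The maximum principle therefore shows that

$$
t\longmapsto|w(t)-\bar w(t)|_\infty\quad\text{is nonincreasing.} \tag{9}
$$

This only requires the two solutions to be continuous, and classical outside finitely many times.

**Lemma 4.** *Let $w_0\in C^1$ with $|w_0|_\infty\le M$, and set $N=\lceil M/\varepsilon\rceil$. The solution of (8) started from $w_0$ exists on $[0,S]$, and*

$$
|w(t)|_\infty\le M,\qquad|\nabla w(t)|_\infty\le8^Nt^{-1/2}.
$$

*Proof.* For $0\le k\le N$, let $w^k$ be the maximal solution started from $kw_0/N$. We show by induction that it exists on $[0,S]$ and satisfies $|\nabla w^k(t)|_\infty\le8^kt^{-1/2}$. This is clear for $w^0=0$.

Assume the claim for $k-1$. As long as $w^k$ exists, (9) gives

$$
|w^k-w^{k-1}|\le M/N\le\varepsilon,\qquad|w^k|\le M .
$$

Lemma 3, applied with $\bar w=w^{k-1}$ and $B=8^{k-1}$, yields the gradient bound for $w^k$. This bound excludes explosion. Finally, $w^N=w$. ∎

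#### 3.3.3 Step 3: the noise as a last piece

We now prove (i). Let $\delta$ be given by Lemma 1. Choose $K\ge1$ such that $|f^{ij}(y)p_ip_j|\le K|p|^2$ for $|y|\le M+1$, and let $N$ be as in Lemma 4. We choose first an integer $n\ge2$, and then $t_*\in(0,1]$, such that

$$
2M\,8^N(n-1)^{-\eta/2}\le\frac\delta8,\qquad(M+cn)\,t_*^{\eta/2}\le\frac\delta8 . \tag{10}
$$

We set

$$
A=\frac\delta2(2n)^{\eta/2},\qquad\Phi(t)=t^{\eta/2}|u(t)|_\eta .
$$

We claim that $\Phi(t)<A$ as long as $t\le t_*\wedge T$, $t<\zeta$ and $|u|\le M$ on $[0,t]$.

By (P5), $\Phi$ is continuous on $(0,\zeta)$. For small $t$, Lemma 1(a) with $\theta=t$ gives

$$
\Phi(t)\le t^{\eta/2}|u_0|_\eta+\delta/8<A .
$$

If the claim fails, there is therefore a first time $t$ in the stated range at which $\Phi(t)=A$. Put

$$
\theta=\frac t{2n},\qquad\lambda=\theta^{\eta/2},\qquad t_j=\frac t2+j\theta\quad(0\le j\le n).
$$

Then $\lambda\le\delta$ by (10). Since $t_n=t$, $\Phi(t_j)\le A$ and $t_j\ge t/2$, we have

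$$
\lambda|u(t_n)|_\eta=\frac\delta2,\qquad\lambda|u(t_j)|_\eta\le2^{\eta/2}\,\frac\delta2\le\delta . \tag{11}
$$

**Construction of the frozen equation.** By (11), Lemma 1 applies on each interval $[t_j,t_{j+1}]$. Let $v_j$ be the corresponding solution of (6), so that

$$
v_j(t_j)=u(t_j),\qquad|v_j|\le M+1,\qquad|v_j(t_{j+1})-u(t_{j+1})|_\infty\le\lambda .
$$

We define $a=f(v_j)$ on $(t_j,t_{j+1}]$. This field satisfies the assumptions of Step 2 on $[t_0,t_n]$, and each $v_j$ solves (8) on its own interval.

By mollifying $u(t_0)$, we find a smooth $w_0$ with $|w_0|_\infty\le M$ and $|w_0-u(t_0)|_\infty\le\lambda$. Let $w$ be the solution of (8) on $[t_0,t_n]$ started from $w_0$, as provided by Lemma 4.

**The last increment is small.** Applying (9) to $v_j$ and $w$, we obtain

$$
|u(t_{j+1})-w(t_{j+1})|_\infty\le\lambda+|u(t_j)-w(t_j)|_\infty .
$$

Consequently,

$$
|u(t_{n-1})-w(t_{n-1})|_\infty\le n\lambda . \tag{12}
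$$

On the other hand, Lemma 4 and the inequality $[\varphi]_\eta\le(2|\varphi|_\infty)^{1-\eta}|\nabla\varphi|_\infty^\eta$ give

$$
\lambda|w(t_{n-1})|_\eta\le M\lambda+2M\,8^N(n-1)^{-\eta/2}. \tag{13}
$$

**Conclusion of the step.** We argue as in Lemma 3, with Lemma 1(a) on $[t_{n-1},t_n]$ in place of Duhamel's formula. Using (2) and (10)–(13), we find

$$
\begin{aligned}
\frac\delta2=\lambda|u(t_n)|_\eta
&\le\frac\delta8+\lambda|P_\theta w(t_{n-1})|_\eta+\lambda|P_\theta(u-w)(t_{n-1})|_\eta\\
&\le\frac\delta8+2M\,8^N(n-1)^{-\eta/2}+(M+cn)\lambda\\
&\le\frac{3\delta}8 .
\end{aligned}
$$

This contradiction proves the claim, and hence (4) for $t\le t_*$. For $t>t_*$, we apply the claim to the solution restarted at time $t-t_*$. The last assertion of (i) follows from (4) and (P5).

#### 3.3.4 Step 4: conclusion

We now assume (H₁) and (H₂). For $s\in[0,T]$ and $b\in\mathbb R$, let $u^{s,b}$ be the solution started at time $s$ from the constant $b$.

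Subtracting $b\mathbf 1$ in (3) shows that $u^{s,b}-b$ solves the same equation with initial condition $0$ and recentred coefficients

$$
f(b+\cdot),\quad g(b+\cdot),\quad h(b+\cdot),\quad\sigma(b+\cdot).
$$

By (H₂), these coefficients obey bounds which do not depend on $b$. We apply Lemma 1(a) with $M=1$ and $\varphi=0$. It provides $\theta_0>0$, independent of $b$ and $s$, such that $u^{s,b}$ exists on $[s,s+\theta_0]$ and satisfies $|u^{s,b}-b|\le1$ there.

Let $s<\zeta\wedge T$ and $m=|u(s)|_\infty$. Lemma 2 places $u$ between $u^{s,-m}$ and $u^{s,m}$. Hence

$$
|u(t)|_\infty\le|u(s)|_\infty+1\qquad\text{for }t\in[s,s+\theta_0],\ t<\zeta .
$$

By iteration, (5) holds for $t<\zeta\wedge T$. Part (i) then excludes $\zeta\le T$. Since $T$ is arbitrary, $\zeta=\infty$, and Theorem 1 is proved. ∎

## 4. Existence under more general conditions

### 4.1 Unbounded coefficients

Assumption (H₂) was used only to construct barriers, and it can be weakened. We write $\langle y\rangle=1+|y|$.

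**(H₂′)** There is $\rho\in[0,1]$ such that, for every $k\ge0$,

$$
\begin{gathered}
|h^{(k)}(y)|+|\sigma^{(k)}(y)|\le C_k\langle y\rangle^{\rho(1-k)},\\
|g^{(k)}(y)|\le C_k\langle y\rangle^{-\rho k},\qquad
|f^{(k)}(y)|\le C_k\langle y\rangle^{-\rho(1+k)}.
\end{gathered}
$$

The case $\rho=0$ is (H₂), while $\rho=1$ allows $h$ and $\sigma$ to grow linearly.

**Theorem 2.** *Assume (H₁).*

*(i) For arbitrary smooth coefficients and constants $b\le u_0\le b'$, the explosion times satisfy $\zeta(u_0)\ge\zeta(b)\wedge\zeta(b')$.*

*(ii) Under (H₂′), every solution is global.*

*Proof.* If $\zeta(u_0)<\zeta(b)\wedge\zeta(b')$, Lemma 2 shows that $u$ is bounded on $[0,\zeta(u_0))$. This contradicts Theorem 1(i) and proves (i).

For (ii), set $\omega=\langle b\rangle^\rho/4$. Then $(u^{s,b}-b)/\omega$ solves the equation with initial condition $0$ and coefficients

$$
\omega f(b+\omega\,\cdot),\quad g(b+\omega\,\cdot),\quad\omega^{-1}h(b+\omega\,\cdot),\quad\omega^{-1}\sigma(b+\omega\,\cdot).
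$$

For $|y|\le2$, the ratio $\langle b+\omega y\rangle/\langle b\rangle$ lies in $[1/2,3/2]$. By (H₂′), each derivative of the new coefficients is therefore bounded on $[-2,2]$, uniformly in $b$.

Lemma 1(a) gives $\theta_0>0$, independent of $b$ and of $s\in[0,T]$, such that $|u^{s,b}-b|\le\omega$ on $[s,s+\theta_0]$. By Lemma 2,

$$
1+|u(t)|_\infty\le\tfrac54\big(1+|u(s)|_\infty\big)\qquad\text{for }t\in[s,s+\theta_0],\ t<\zeta .
$$

Thus $u$ is bounded on $[0,\zeta\wedge T)$, and Theorem 1(i) concludes the proof. ∎

### 4.2 Targets of nonpositive curvature

Theorem 1(i) is false for general systems, even without noise, because the harmonic map flow into a sphere can explode [10]. It does extend to the geometric equations of [3] when the target is a Cartan–Hadamard manifold.

**Theorem 3.** *Let $u$ take its values in $\mathbb R^m$, equipped with a smooth complete metric of nonpositive sectional curvature. Assume that the quadratic term of (1) is $\sum_i\Lambda(u)(\partial_iu,\partial_iu)$, where $\Lambda$ denotes the Christoffel symbols. Then Theorem 1(i) holds, for arbitrary smooth $g,h,\sigma$ and an arbitrary model.*

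*Proof.* The proofs of Lemmas 1 and 3 apply without change to vector-valued functions. Equation (6) is now the harmonic map flow, and we use it in place of (8).

The squared Riemannian distance is smooth and jointly convex. Hence $\max_x\operatorname{dist}(w,\bar w)$ is nonincreasing along any two solutions of this flow, a property which goes back to [15]. This replaces (9).

Let $\mathcal B$ be a closed geodesic ball centred at $0$ and containing $\{|y|\le M\}$. It is compact, and it is preserved by the flow because constants are solutions. On $\mathcal B$, the quadratic term is bounded by $K|\nabla w|^2$ for some $K\ge1$. The Riemannian and Euclidean distances are comparable there, within some factor $\ell\ge1$.

We take $N\ge\ell^2M/\varepsilon$. Consecutive solutions in the proof of Lemma 4 then differ by at most $\varepsilon$, so the existence statement and the gradient bound of that lemma remain valid.

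In Step 3, we sum the errors in the Riemannian distance. This gives (12) with $\ell^2n\lambda$ on the right, while (13) holds with $\max_{\mathcal B}|y|$ in place of $M$. After the same changes in (10), we reach the same contradiction. ∎

## 5. Application to stochastic PDEs

The preceding results are deterministic. Their exceptional set is therefore the same for all initial conditions.

**Theorem 4.** *Let $(Z_n)$ be random smooth models which converge in probability to $Z$ on compact time intervals, and assume (H₂′). Almost surely, the solutions driven by $Z$ are global for all initial times and all initial conditions in $C^\eta$. For every $u_0\in C^\eta$ and $T>0$, the solutions driven by $Z_n$ converge in probability to the solution driven by $Z$, uniformly on $[0,T]\times\mathbb T^d$.*

*Proof.* Every subsequence of $(Z_n)$ has a further subsequence which converges almost surely on all compact time intervals. Thus (H₁) holds almost surely, and Theorem 2 applies. Since $\zeta=\infty$, (P5) gives convergence on $[0,T]$ along that further subsequence. This implies convergence in probability. ∎

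The required convergence of models is known in the following cases.

**The generalised KPZ equation with white noise.** For $d=1$, space-time white noise corresponds to $\alpha$ slightly below $1/2$, and the renormalised models converge [7], [2]. Under (H₂′), the solutions are therefore global for every choice of the finite renormalisation constants.

**The anisotropic KPZ equation.** Let $d\ge2$ and $\alpha<\alpha'<1$. Let $\xi$ be a centred stationary Gaussian noise on $\mathbb R\times\mathbb T^d$ whose covariance $\mathcal C$ is smooth away from the origin, with

$$
|\partial^k\mathcal C(z)|\le C_k\|z\|^{2\alpha'-4-|k|}.
$$

Here $|k|$ is the parabolic length of $k$. All symbols have degree greater than $-2\ge-(d+2)/2$, and the BPHZ models converge by [7]. Theorem 4 applies however small $\alpha'$ is. In particular, the renormalised equation

$$
\partial_tu=\Delta u+(\partial_1u)^2-(\partial_2u)^2+\xi
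$$

is globally well posed on $\mathbb T^2$ for noises whose regularity is arbitrarily close to that of space-time white noise.

**The dynamical sine-Gordon model.** Let $4\pi\le\beta^2<8\pi$. After subtraction of the Gaussian part, the equation has the form (1), up to a constant change of time and a smooth forcing term. Here $f=g=h=0$, the coefficients $\sigma^l$ are $\sin(\beta u)$ and $\cos(\beta u)$, and the noises are the real and imaginary parts of an imaginary multiplicative chaos. The exponent $\alpha$ is slightly below $2-\beta^2/(4\pi)$, and the models converge by [8]. The solutions are therefore global throughout the subcritical regime.

**The generalised parabolic Anderson model.** For spatial white noise on $\mathbb T^2$, the model constructed in [13] is invariant under time translations. Under (H₂), the number $\theta_0$ in (5) can then be chosen independently of $T$. The uniform norm thus grows at most linearly in time, where [6] gives a polynomial bound under weaker smoothness assumptions on $\sigma$.

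## 6. Conclusion

We have shown that a subcritical scalar generalised KPZ equation on the torus can explode only through its uniform norm, and that it does not explode under (H₁) and (H₂′). As in [17], a large datum is reached through finitely many recentred problems which all obey the same smallness condition. The argument does not cover the whole space or quasilinear equations. For systems, it gives only the criterion of Theorem 3, and global existence remains to be proved.

## 7. Appendix

### 7.1 A1: Proof of Lemma 1

We may take $s=0$. Below, $C$ denotes constants which depend only on the quantities listed in the lemma, and not on $\delta$ or $\theta$.

We consider elements of $\mathcal D^{\gamma,\eta}$ with values in the span of $\mathcal U$, equipped with the complete norm

$$
\mathcal N(W)=\|W\|_{\gamma,0}+\lambda\|W\|_{\gamma,\eta}.
$$

By (P2),

$$
\mathcal N(\mathcal PY)\le C\lambda^2\|Y\|_* . \tag{14}
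$$

We look for $U=G\varphi+W$ with $\mathcal N(W)\le\delta$. The $\mathbf 1$-component of such a $U$ is bounded by $M+1$. Since all the other degrees exceed $\eta$, the definition of the norms gives

$$
\|G\varphi\|_{\gamma,0}\le|\varphi|_\infty+\lambda\|G\varphi\|_{\gamma,\eta}.
$$

Together with (P1), this yields

$$
\|U\|_{\gamma,0}\le C,\qquad\lambda\|U\|_{\gamma,\eta}\le C\delta .
$$

We estimate all compositions in $\mathcal D^{\gamma,0}$, by (P3). The possibly large norm $\|U\|_{\gamma,\eta}$ then enters only through the factors $\partial_iU$. By (P4) and $\lambda\le\delta$,

$$
\lambda^2\|Q(U)\|_*\le C\delta^2,\qquad\lambda^2\|L(U)\|_*\le C(\lambda\delta+\lambda^2)\le C\lambda\delta . \tag{15}
$$

Let $U'=G\varphi+W'$ be a second element of the same form. Changing one factor at a time, we obtain

$$
\begin{aligned}
\lambda^2\big(\|Q(U)-Q(U')\|_*+\|L(U)-L(U')\|_*\big)
&\le C\delta^2\|W-W'\|_{\gamma,0}+C\delta\lambda\|W-W'\|_{\gamma,\eta}\\
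&\le C\delta\,\mathcal N(W-W').
\end{aligned}
$$

In view of (14), if $\delta$ is small enough, both maps

$$
W\mapsto\mathcal P\big[(Q+L)(G\varphi+W)\big],\qquad W\mapsto\mathcal P\big[Q(G\varphi+W)\big]
$$

preserve the ball $\{\mathcal N\le\delta\}$ and are contractions of ratio at most $1/2$. We denote their fixed points by $W$ and $W_0$. By (14) and (15),

$$
\mathcal N(W)\le C\delta^2,\qquad\mathcal N(W-W_0)\le2\,\mathcal N\big(\mathcal P[L(G\varphi+W)]\big)\le C\delta\lambda . \tag{16}
$$

*Proof of (a).* Let $y(r)=u(r)-P_r\varphi$, which is the $\mathbf 1$-component of $W$. Then $|y|\le\mathcal N(W)\le1$. For $|x-x'|\le\theta^{1/2}$, the definition of $\|W\|_{\gamma,0}$ and the bounds on $\Gamma$ give

$$
|y(\theta,x)-y(\theta,x')|\le C\,\mathcal N(W)\sum_b\Big(\frac{|x-x'|}{\theta^{1/2}}\Big)^b\le C\,\mathcal N(W)\,\frac{|x-x'|^\eta}\lambda .
$$

The sum runs over $\gamma$ and the finitely many degrees in $[\alpha,\gamma)$. For $|x-x'|>\theta^{1/2}$, the final bound follows directly from $|y|\le\mathcal N(W)$.

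Hence $\lambda|y(\theta)|_\eta\le C\delta^2$, which is at most $\delta/8$ for small $\delta$. Since $u(\theta)\in C^\eta$, the solution continues beyond $\theta$.

*Proof of (b).* The second map preserves the closed set of polynomial-valued elements, so $G\varphi+W_0$ is polynomial-valued. Its $\mathbf 1$-component $v$ is bounded by $M+1$ and solves (6) in the sense of distributions. It is continuous up to time $0$ by (P5).

Since $\gamma>1$, both $v$ and $\nabla v$ are locally Hölder continuous at positive times. Schauder's estimates then show that $v$ is smooth there. Finally, (16) gives $|u-v|\le C\delta\lambda\le\lambda$ for small $\delta$. ∎

### 7.2 A2: Proof of Lemma 2

By (H₁) and the continuity statement in (P5), it suffices to treat a smooth model. We take $0$ as the initial time. The aim is to show that $u$ solves a classical scalar equation which does not depend on its initial condition.

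**The coefficients of the expansion.** By (3),

$$
U=u\mathbf 1+p_iX_i+\sum_{|\tau|<\gamma-2}u_\tau\,\mathcal I\tau,
$$

where $u_\tau$ is the coefficient of $\tau$ in $Q(U)+L(U)$. We claim that, for $|\tau|\le0$, this coefficient is a fixed polynomial in $p$ of degree at most $|\tau|+2$, whose coefficients are smooth functions of $u$.

If $\mathcal I\tau'$ is a factor of $\tau$, the remaining factors have total degree at least $\alpha-2$. If $\mathcal I_i\tau'$ is a factor, they have total degree at least $\alpha-1$. In both cases $|\tau'|\le|\tau|-\alpha$, so we may argue by induction on $|\tau|$.

Consider the terms which contribute to $u_\tau$. By the induction hypothesis, a symbol of degree $b$ in $U$ carries a polynomial in $p$ of degree at most $b$. By Taylor's formula, the same holds in any smooth function of $U$. In $\partial_iU$, a symbol of degree $b$ carries a polynomial of degree at most $b+1$. Each term of $Q+L$ contains either at most two derivatives, or one symbol $\Xi_l$, whose degree exceeds $-2$. This proves the claim.

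In particular, $u_\tau$ is at most quadratic in $p$ when $|\tau|\le0$, and it does not depend on $p$ when $|\tau|<-1$.

**The classical equation.** Locally at positive times,

$$
u(z')=(\Pi_zU(z))(z')+O(\|z'-z\|^\gamma).
$$

Since $\gamma>1$, we may differentiate in space at $z'=z$. Symbols of degree greater than $1$ do not contribute, and no symbol $\mathcal I\tau$ has degree $1$ because $\alpha$ is irrational. Therefore

$$
\partial_iu(z)=p_i(z)+\sum_{|\tau|<-1}u_\tau(z)\,(\partial_i\Pi_z\mathcal I\tau)(z).
$$

Thus $p-\nabla u$ is a fixed smooth function of $(z,u)$.

For a smooth model, the reconstruction of $Y$ is $z\mapsto(\Pi_zY(z))(z)$, see [13, Remark 3.15]. Moreover, $(\Pi_z\tau)(z)=0$ when $|\tau|>0$. It follows that

$$
\partial_tu-\Delta u=\sum_{|\tau|\le0}u_\tau(z)\,(\Pi_z\tau)(z)=\Psi(z,u,\nabla u).
$$

The function $\Psi$ is smooth, is a polynomial of degree at most two in its last argument, and is the same for all solutions. By Schauder's estimates, $u$ is a classical solution at positive times. Finally, $U\in\mathcal D^{\gamma,\eta}$ gives

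$$
|\nabla u(t)|_\infty\le Ct^{(\eta-1)/2}
$$

up to any fixed time before $\zeta$.

**Comparison.** Let $u$ and $u'$ be two solutions with $u(0)\le u'(0)$. We work on a compact time interval on which both exist, and set

$$
\mu(t)=\max_x\big(u(t,x)-u'(t,x)\big)^+ .
$$

This function is continuous, it is locally Lipschitz at positive times, and $\mu(0)=0$. At a spatial maximum of $u-u'$, the two gradients coincide and $\Delta(u-u')\le0$. Hence, for almost every $t$,

$$
\mu'(t)\le C\big(1+|\nabla u(t)|_\infty^2\big)\mu(t)\le C\,t^{\eta-1}\mu(t).
$$

Since $t^{\eta-1}$ is integrable at $0$, Gronwall's lemma gives $\mu=0$. ∎
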